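\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mmod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\bfalp}{{\boldsymbol\alpha}}
\newcommand{\bfbet}{{\boldsymbol\beta}}
\newcommand{\grf}{{\mathfrak f}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\dbF}{{\mathbb F}}
\newcommand{\dbR}{{\mathbb R}}
\newcommand{\dbT}{{\mathbb T}}
\newcommand{\dbZ}{{\mathbb Z}}
\newcommand{\er}{{\mathrm e}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Vinogradov's mean value theorem]{On Vinogradov's mean value theorem:\\
strongly diagonal behaviour\\ via entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the estimates of Ford and Wooley for Vinogradov's
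integral, in particular of the bound $J_{s,k}(X)\ll X^{s+\eps}$ for
$1\le s\le\frac14(k+1)^2$. The argument reaches the critical exponent
$s=\frac12k(k+1)$, and so gives a new proof of the whole main conjecture. It uses
neither induction on the degree nor an iteration of mixed mean values. Its
principal tool is Jensen's inequality.
\end{abstract}
\maketitle

\section{Introduction}

Essentially sharp bounds in Vinogradov's mean value theorem have been obtained by
two methods, efficient congruencing and decoupling. Both pass information
repeatedly through a family of auxiliary mean values. Our purpose in this paper
is to replace that process by one inequality, integrated over one real parameter.

For natural numbers $s$ and $k$, let $J_{s,k}(X)$ count the solutions of
\begin{equation}\label{1.1}
x_1^j+\dots+x_s^j=y_1^j+\dots+y_s^j\quad(1\le j\le k)
\end{equation}
in integers $1\le x_i,y_i\le X$. The \emph{main conjecture}, now a theorem, is
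the statement that
\begin{equation}\label{1.2}
J_{s,k}(X)\ll_{s,k,\eps}X^\eps\bigl(X^s+X^{2s-\frac12k(k+1)}\bigr)
\end{equation}
for every $\eps>0$. The term $X^s$ accounts for the diagonal solutions. Ford and
Wooley \cite[Theorem 1.1]{FW}, developing the efficient congruencing method of
\cite{W12}, were the first to obtain the diagonal bound in a range of $s$ of
length comparable to $k^2$.

\begin{theorem}[Ford and Wooley]\label{theorem1.1}
If $k\ge4$ and $1\le s\le\frac14(k+1)^2$, then
$J_{s,k}(X)\ll_{k,\eps}X^{s+\eps}$ for every $\eps>0$.
\end{theorem}

They derive this, along with their bounds for larger $s$, from the following
estimate \cite[Theorem 1.3]{FW}.

\begin{theorem}[Ford and Wooley]\label{theorem1.2}
Let $k\ge2$, and let $r$ and $t$ be integers with $1\le r\le k$,
$\max\{2,\frac12(k-1)\}\le t\le k$ and $r+t\ge k$. Put
\[
\kappa=r(t+1)-\tfrac12(t+r-k)\Bigl(t+r-k-1+\frac{2r-2}{t-1}\Bigr).
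\]
Then $J_{r(t+1),k}(X)\ll_{k,\eps}X^{2r(t+1)-\kappa+\eps}$ for every $\eps>0$.
\end{theorem}

Our argument is most natural at the critical exponent $s=\frac12k(k+1)$. In
\S\S2 to 6 we therefore prove the following form of \eqref{1.2}, from first
principles.

\begin{theorem}\label{theorem1.3}
For each $k\ge2$ there is a number $C=C(k)$ such that, for all natural numbers
$s$ and all $X\ge3$, one has
\[
J_{s,k}(X)\le X^{C/\log\log X}\bigl(X^s+X^{2s-\frac12k(k+1)}\bigr).
\]
\end{theorem}

Theorem \ref{theorem1.1} follows because $\frac14(k+1)^2\le\frac12k(k+1)$.
Theorem \ref{theorem1.2} follows once we know that $\kappa\le r(t+1)$ and
$\kappa\le\frac12k(k+1)$. The first inequality holds because $t+r-k$ is a
non-negative integer. For the second, put $u=k-r$ and $v=k-t$, so that
$0\le u\le t$ and $v\ge0$. On expanding, one finds that
\[
\tfrac12k(k+1)-\kappa=\tfrac12u(u+1)+\tfrac12v(v-1)+(v-u)\frac{t-u}{t-1}.
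\]
When $u=0$, every term on the right is non-negative. When $u\ge1$, the last term
is at least $-u$ and the first is at least $u$.

The main conjecture was proved for $k=3$ by Wooley \cite{W16}, whose argument was
simplified by Heath-Brown \cite{HB}. It was proved in general by Bourgain,
Demeter and Guth \cite{BDG}, and then by Wooley \cite{W19}. The simplest earlier
route to Theorems \ref{theorem1.1} and \ref{theorem1.2} known to us is the short
proof of decoupling for the moment curve by Guo, Li, Yung and Zorin-Kranich
\cite{GLYZ}. Each of \cite{BDG,GLYZ,W19} proceeds by induction on the degree. To
sustain the induction, each proves a more general statement, with arbitrary
coefficients or functions and with perturbations of the curve
$(x,x^2,\dots,x^k)$. Each then solves a system of recursive inequalities between
auxiliary mean values. The proof in \cite{FW} stays in one degree, but it too
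requires an iteration, with a fresh conditioning of the variables at every stage.
None of these steps is needed here. We work with one degree, one fixed prime and
the unweighted system \eqref{1.1}, and we condition the variables once. The
explicit factor in Theorem \ref{theorem1.3} is a by-product for which no record
is claimed. Schippa \cite{Sch} has a factor of this shape when $k=3$, and
Johnsrude and Lin \cite[Theorem 1.5]{JL} give a smaller one for general $k$.

In outline, we regard the conditioned integrand as a probability density $\rho$
on the torus, and measure its concentration at each $p$-adic scale $p^c$ by an
entropy. We then compare $J_{s,k}(X)$ with $p^{bs}J_{s,k}(X/p^b)$. Splitting the
variables into classes modulo $p^b$ has a cost, determined by the concentration
of $\rho$ at the scales $c\le b$. It also brings a gain, determined by the scales
$c\le kb$, because the modulus of a sum over one class is invariant under a large
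group of translations. We do not compare cost and gain for any individual $b$.
Instead we average with $1/b$ uniformly distributed. The gain at each scale then
pays for the cost at that same scale, provided that $s/k\le\frac12(k+1)$.

Several ingredients are borrowed, although we prove all that we use. Lemma
\ref{lemma3.1} is the simplest form of the congruence argument of Linnik
\cite{Lin}. Lemma \ref{lemma3.2}(ii) is the analogue modulo $p$ of the
transversality used in \cite[\S3.2]{GLYZ}, and Lemma \ref{lemma3.2}(iii) is the
familiar source of the congruences in efficient congruencing. Lemma
\ref{lemma4.1} is the broad--narrow argument of Bourgain and Guth \cite{BG}. The
inequality \eqref{5.4} is the submodularity of Shannon entropy. The idea of
treating an anisotropic box one scale at a time, which lies behind the weights in
Lemma \ref{lemma5.2}, occurs in Guth's proof of the multilinear Kakeya inequality
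\cite{Gut} and in the subcritical multislicing estimate of B\'enard and He
\cite{BH}. A different entropy, that of the coefficients, has recently been
applied to decoupling for the paraboloid in $\dbR^3$; see Oliveira and Ramos
\cite{OR}, and the work of Lai and Xu cited there. What we believe to be new is
the inequality of Lemma \ref{lemma5.2}, together with the averaging in \S6.

\section{Preliminaries}

From now on we fix $k\ge2$, put
\[
s=\tfrac12k(k+1),
\]
and write $J(X)$ for $J_{s,k}(X)$. Let $p$ be the least prime with
\begin{equation}\label{2.1}
p^{s-1}\ge2(2k)^{2s}.
\end{equation}
In particular $p>k$. Implicit constants depend only on $k$ unless we indicate
otherwise. We write $\er(z)=\er^{2\pi iz}$, and use $\oint$ for integration over
$\dbT^k=(\dbR/\dbZ)^k$.

Let $n$ be a natural number, to be chosen in \S6. For integers $b$ and $\eta$
with $0\le b\le n$, put
\[
\grf_b(\bfalp;\eta)=\sum_{\substack{1\le x\le p^n\\ x\equiv\eta\mmod{p^b}}}
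\er(\alpha_1x+\dots+\alpha_kx^k).
\]
Here $x$ runs over an arithmetic progression of length $p^{n-b}$. By the binomial
theorem, the system \eqref{1.1} is invariant under translation and dilation, and
so orthogonality gives
\begin{equation}\label{2.2}
\oint|\grf_b(\bfalp;\eta)|^{2s}\,d\bfalp=J(p^{n-b}).
\end{equation}

Let $\xi_1,\dots,\xi_k$ be integers that are distinct modulo $p$. They are
arbitrary in \S\S3 and 5, and Lemma \ref{lemma4.1} supplies the choice used in
\S6. Define
\begin{equation}\label{2.3}
G(\bfalp)=\prod_{i=1}^k|\grf_1(\bfalp;\xi_i)|^2,\qquad
Z=\oint G^{s/k},\qquad \rho=Z^{-1}G^{s/k}.
\end{equation}
Since $G$ is a non-zero trigonometric polynomial, $\rho$ is a probability density
that is positive almost everywhere. For $1\le b\le n$, we also put
\begin{equation}\label{2.4}
S_{b,i}(\bfalp)=\sum_{\substack{1\le\eta\le p^b\\ \eta\equiv\xi_i\mmod p}}
|\grf_b(\bfalp;\eta)|^2.
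\end{equation}

When $H$ is a finite subgroup of $\dbT^k$ and $u$ is a non-negative measurable
function, write
\[
u_H(\bfalp)=\frac1{|H|}\sum_{\bfbet\in H}u(\bfalp+\bfbet).
\]
This function is $H$-invariant, has the same integral as $u$, and satisfies
$(u_H)_K=u_{H+K}$. A change of variables shows that
\begin{equation}\label{2.5}
\oint uv=\oint u_Hv\quad\text{whenever $v\ge0$ is $H$-invariant}.
\end{equation}
For each integer $c\ge0$ let $B_c=(p^{-c}\dbZ/\dbZ)^k$. We abbreviate $G_{B_c}$
to $G_c$ and $\rho_{B_c}$ to $\rho_c$. Thus $\rho_0=\rho$.

\section{Auxiliary congruences and subgroups}

The two lemmata of this section contain all the arithmetic that we need beyond
\eqref{2.2}.

\begin{lemma}\label{lemma3.1}
For $1\le b\le n$, one has $G_b=S_{b,1}\cdots S_{b,k}$.
\end{lemma}

\begin{proof}
Expand $G$ as a sum over the integers $1\le x_i,y_i\le p^n$ with
$x_i\equiv y_i\equiv\xi_i\mmod p$ for $1\le i\le k$. Averaging over $B_b$ retains
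exactly those terms for which
\begin{equation}\label{3.1}
x_1^j+\dots+x_k^j\equiv y_1^j+\dots+y_k^j\mmod{p^b}\quad(1\le j\le k).
\end{equation}
Since $p>k$, Newton's identities show that for such a term the polynomials
$\prod_m(z-x_m)$ and $\prod_m(z-y_m)$ are congruent modulo $p^b$. Put $z=x_i$. As
$p\nmid x_i-y_m$ for $m\ne i$, we obtain $x_i\equiv y_i\mmod{p^b}$ for each $i$.
These congruences in turn imply \eqref{3.1}, and the terms satisfying them sum to
$S_{b,1}\cdots S_{b,k}$.
\end{proof}

We let a real polynomial $\beta_0+\beta_1z+\dots+\beta_kz^k$ represent the point
$(\beta_1,\dots,\beta_k)$ of $\dbT^k$, ignoring its constant term. Given integers
$c\ge1$ and $\eta$, and a real number $\tau\ge0$, let $V_c(\eta,\tau)$ be the
subgroup of $B_c$ generated by the points
\[
p^{-c}(z-\eta)^l\quad(l\in\dbZ,\ \tau<l\le k),
\]
and put
\[
H_c(\eta,\tau)=B_{c-1}+V_c(\eta,\tau).
\]

\begin{lemma}\label{lemma3.2}
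These groups have the following properties.
\begin{enumerate}
\item[(i)] The group $H_c(\eta,\tau)$ depends only on $c$, on
$\lfloor\tau\rfloor$ and on $\eta$ modulo $p$. It equals $B_c$ when $\tau<1$, and
$B_{c-1}$ when $\tau\ge k$.
\item[(ii)] If $\xi\not\equiv\eta\mmod p$ and $j\in\{0,1,\dots,k\}$, then
$H_c(\xi,j)+H_c(\eta,k-j)=B_c$.
\item[(iii)] If $1\le b\le n$ and $b\tau\ge c$, then $|\grf_b(\bfalp;\eta)|$ is
$V_c(\eta,\tau)$-invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
Each point of $B_c$ is represented by $p^{-c}P$ for some $P\in\dbZ[z]$ of degree
at most $k$. Send this point to the derivative $P'$, reduced modulo $p$. Since
$p>k$, this defines a homomorphism, with kernel $B_{c-1}$, from $B_c$ onto the
space of polynomials over $\dbF_p$ of degree less than $k$. The group
$H_c(\eta,\tau)$ is the preimage of the subspace of multiples of
$(z-\eta)^{\lfloor\tau\rfloor}$, and (i) follows.

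The two subspaces arising in (ii) have dimensions $k-j$ and $j$. They meet only
in $0$, since a common element has degree less than $k$ and is divisible by
$(z-\xi)^j(z-\eta)^{k-j}$. They therefore span the whole space, which proves
(ii).

In (iii), each $l>\tau$ has $bl\ge c$, so that $p^{-c}(x-\eta)^l$ is an integer
whenever $x\equiv\eta\mmod{p^b}$. Translating $\bfalp$ by the corresponding
generator thus multiplies every term of $\grf_b(\bfalp;\eta)$ by the same number
$\er(-p^{-c}(-\eta)^l)$, which has modulus $1$.
\end{proof}

\section{The conditioning step}

We next show that $Z$ controls $J(p^n)$ whenever $J$ grows at least at the
diagonal rate between $p^{n-1}$ and $p^n$.

\begin{lemma}\label{lemma4.1}
Suppose that $J(p^n)\ge p^sJ(p^{n-1})$. Then $\xi_1,\dots,\xi_k$ may be chosen,
distinct modulo $p$, so that $J(p^n)\ll Z$.
\end{lemma}

\begin{proof}
For a given $\bfalp$, arrange the $p$ numbers $|\grf_1(\bfalp;\xi)|$
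$(1\le\xi\le p)$ in decreasing order as $m_1\ge\dots\ge m_p$. Then
$|\grf_0(\bfalp;0)|\le km_1+pm_k$ and $m_k^k\le m_1\cdots m_k$, so that
\[
|\grf_0(\bfalp;0)|^{2s}\le(2k)^{2s}\sum_{\xi=1}^p|\grf_1(\bfalp;\xi)|^{2s}
+(2p)^{2s}\sum_{1\le\xi_1<\dots<\xi_k\le p}\
\prod_{i=1}^k|\grf_1(\bfalp;\xi_i)|^{2s/k}.
\]
Integrate, and apply \eqref{2.2}. The left hand side gives $J(p^n)$. The first
term on the right gives $(2k)^{2s}pJ(p^{n-1})$, which is at most $\frac12J(p^n)$
by \eqref{2.1} and our hypothesis. The lemma follows on choosing the $k$-tuple
that contributes most to the second term.
\end{proof}

\section{The entropy step}

For a function $u$ that is positive almost everywhere, write
\[
\calL(u)=\oint\rho\log_pu,
\]
where $\log_p$ is the real logarithm to base $p$. Then
$\calL(uv)=\calL(u)+\calL(v)$, and Jensen's inequality gives
\begin{equation}\label{5.1}
\calL(u)\le\log_p\oint\rho u.
\end{equation}
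We apply $\calL$ only to finite products of powers of the functions $G$, $G_b$,
$S_{b,i}$ and $\rho_H$. Each of these functions is bounded, and is at least a
positive constant multiple of $\rho$, the constants here being allowed to depend
on all parameters (for $S_{b,i}$, use Lemma \ref{lemma3.1}). Since $\rho\log\rho$
is bounded, every value of $\calL$ below is finite.

For integers $c\ge1$ and real $\tau\ge0$, define
\begin{equation}\label{5.2}
\Delta_c(\tau)=\frac1k\sum_{i=1}^k
\calL\bigl(\rho_{c-1}/\rho_{H_c(\xi_i,\tau)}\bigr).
\end{equation}
The $i$th summand is an entropy deficit: it measures how unevenly $\rho$ is
shared among the cosets of $B_{c-1}$ inside a coset of $H_c(\xi_i,\tau)$. By
Lemma \ref{lemma3.2}(i), the function $\Delta_c(\tau)$ depends only on $c$ and
$\lfloor\tau\rfloor$, vanishes for $\tau\ge k$, and satisfies
\begin{equation}\label{5.3}
\Delta_c(0)=\calL(\rho_{c-1}/\rho_c).
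\end{equation}
The excess of cost over gain at the scale $p^c$ will be expressed by the function
\[
\phi_c(\tau)=\tfrac12(k+1)\Delta_c(0)\mathbf 1_{[0,1)}(\tau)-\Delta_c(\tau),
\]
which also vanishes for $\tau\ge k$. We show first that there is no excess on
average.

\begin{lemma}\label{lemma5.1}
For $c\ge1$ and $\tau\ge0$, one has $0\le\Delta_c(\tau)\le k$, and hence
$\phi_c(\tau)\ge-k$. Moreover,
\[
\int_0^\infty\phi_c(\tau)\,d\tau\le0.
\]
\end{lemma}

\begin{proof}
Let $H$ be a group with $B_{c-1}\subseteq H\subseteq B_c$. The index of $B_{c-1}$
in $H$ is at most $p^k$, so that $\rho_{c-1}\le p^k\rho_H$. Also, by \eqref{2.5}
for the group $B_{c-1}$, we have $\oint\rho\rho_H/\rho_{c-1}=\oint\rho_H=1$, so
that $\calL(\rho_H/\rho_{c-1})\le0$ by \eqref{5.1}. Thus
$0\le\calL(\rho_{c-1}/\rho_H)\le k$, and the first assertion follows.

Now let $1\le i\le k$ and $0\le j\le k$. Take $H=H_c(\xi_i,j)$ and
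$K=H_c(\xi_{i+1},k-j)$, where $\xi_{k+1}=\xi_1$. Lemma \ref{lemma3.2}(ii) shows
that $(\rho_K)_H=\rho_c$. Applying \eqref{2.5}, first for $B_{c-1}$ and then for
$H$, we obtain
\[
\oint\rho\,\frac{\rho_H\rho_K}{\rho_{c-1}\rho_c}
=\oint\rho_K\,\frac{\rho_H}{\rho_c}=\oint\rho_H=1.
\]
By \eqref{5.1}, therefore, we have
$\calL\bigl(\rho_H\rho_K/(\rho_{c-1}\rho_c)\bigr)\le0$, or equivalently
\begin{equation}\label{5.4}
\calL(\rho_{c-1}/\rho_H)+\calL(\rho_{c-1}/\rho_K)\ge\calL(\rho_{c-1}/\rho_c).
\end{equation}
Averaging over $i$ gives $\Delta_c(j)+\Delta_c(k-j)\ge\Delta_c(0)$. On summing
over $j$ and recalling that $\Delta_c(k)=0$, we conclude that
\[
\int_0^\infty\Delta_c(\tau)\,d\tau=\sum_{j=0}^k\Delta_c(j)
\ge\tfrac12(k+1)\Delta_c(0).
\]
This is the second assertion.
\end{proof}

The next lemma is the central estimate of the paper. Note that the functions
$\phi_c$ in it do not depend on $\theta$.

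\begin{lemma}\label{lemma5.2}
Let $\theta\ge1/n$ be real, and put $b=\lceil1/\theta\rceil$, so that
$1\le b\le n$. Then
\[
\log_p\frac{Z}{p^{bs}J(p^{n-b})}\le\sum_{c=1}^{kn}\phi_c(c\theta).
\]
\end{lemma}

\begin{proof}
For $1\le i\le k$, introduce the weight
\[
w_i=\prod_{c=1}^{kn}\frac{\rho_{c-1}}{\rho_{H_c(\xi_i,c\theta)}}.
\]
We claim that whenever $\eta\equiv\xi_i\mmod p$, one has
\begin{equation}\label{5.5}
\oint w_i(\bfalp)|\grf_b(\bfalp;\eta)|^{2s}\,d\bfalp=J(p^{n-b}).
\end{equation}
To see this, write $F=|\grf_b(\,\cdot\,;\eta)|^{2s}$, $V_c=V_c(\eta,c\theta)$ and
$H_c=H_c(\xi_i,c\theta)$. By Lemma \ref{lemma3.2}(i) we have $H_c=B_{c-1}+V_c$,
and so $(\rho_{c-1})_{V_c}=\rho_{H_c}$. Let $W_c$ be the product of those factors
of $w_i$ whose index exceeds $c$, so that $W_0=w_i$ and $W_{kn}=1$. For
$1\le c\le kn$, the function $W_c$ is built from averages over groups containing
$B_c$, and is therefore $V_c$-invariant. So is $\rho_{H_c}$. So also is $F$, by
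Lemma \ref{lemma3.2}(iii), because $bc\theta\ge c$. Hence \eqref{2.5}, for the
group $V_c$, gives
\[
\oint FW_{c-1}=\oint\rho_{c-1}\,\frac{FW_c}{\rho_{H_c}}
=\oint\rho_{H_c}\,\frac{FW_c}{\rho_{H_c}}=\oint FW_c.
\]
Thus $\oint Fw_i=\oint F$, and \eqref{5.5} follows from \eqref{2.2}.

The sum \eqref{2.4} has $p^{b-1}$ terms, so by H\"older's inequality
$S_{b,i}^s\le p^{(b-1)(s-1)}\sum_\eta|\grf_b(\,\cdot\,;\eta)|^{2s}$. From
\eqref{5.1} and \eqref{5.5} we therefore obtain
\[
\calL\bigl(w_iS_{b,i}^s/\rho\bigr)\le\log_p\oint w_iS_{b,i}^s
\le\log_p\bigl(p^{bs}J(p^{n-b})\bigr)-s.
\]
We average this inequality over $i$. By \eqref{5.2}, the average of $\calL(w_i)$
is $\sum_{c=1}^{kn}\Delta_c(c\theta)$. By Lemma \ref{lemma3.1}, the average of
$\calL(S_{b,i}^s)$ is $(s/k)\calL(G_b)$. By \eqref{2.3}, we have
$\calL(\rho)=(s/k)\calL(G)-\log_pZ$. Consequently,
\begin{equation}\label{5.6}
\log_p\frac{Z}{p^{bs}J(p^{n-b})}
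\le\frac sk\bigl(\calL(G/G_b)-k\bigr)-\sum_{c=1}^{kn}\Delta_c(c\theta).
\end{equation}

It remains to bound $\calL(G/G_b)$. By \eqref{2.5} for the group $B_b$, we have
$\oint G\rho_b/G_b=\oint\rho_b=1$. Hence \eqref{5.1}, with
$u=G\rho_b/(G_b\rho)$, shows that $\calL(G/G_b)\le\calL(\rho/\rho_b)$. Now
\eqref{5.3} and the bound $\Delta_b(0)\le k$ give
\[
\calL(G/G_b)-k\le\sum_{c=1}^b\Delta_c(0)-k\le\sum_{c=1}^{b-1}\Delta_c(0)
=\sum_{c=1}^{kn}\Delta_c(0)\mathbf 1_{[0,1)}(c\theta),
\]
since $c\le b-1$ precisely when $c\theta<1$. As $s/k=\frac12(k+1)$, substitution
into \eqref{5.6} proves the lemma.
\end{proof}

\section{The averaging process}

We now integrate over $\theta$. This shows that $J$ cannot sustain growth faster
than the diagonal rate over many scales.

\begin{lemma}\label{lemma6.1}
There is a positive number $A=A(k)$ with the following property. If $n\ge1$,
$\lambda>0$ and
\begin{equation}\label{6.1}
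J(p^n)\ge p^{b(s+\lambda)}J(p^{n-b})\quad(1\le b\le n),
\end{equation}
then $\lambda\log n\le A$.
\end{lemma}

\begin{proof}
By the case $b=1$ of \eqref{6.1} and Lemma \ref{lemma4.1}, we may fix
$\xi_1,\dots,\xi_k$ so that $J(p^n)\le p^DZ$, where $D>0$ depends only on $k$.
Let $\theta\ge1/n$ and $b=\lceil1/\theta\rceil$. Then \eqref{6.1} and Lemma
\ref{lemma5.2} yield
\begin{equation}\label{6.2}
\frac\lambda\theta\le\lambda b\le\log_p\frac{J(p^n)}{p^{bs}J(p^{n-b})}
\le D+\sum_{c=1}^{kn}\phi_c(c\theta).
\end{equation}
Since $\phi_c(\tau)=0$ for $\tau\ge k$, Lemma \ref{lemma5.1} shows that for every
$c\ge1$ one has
\[
\int_{1/n}^k\phi_c(c\theta)\,d\theta=\frac1c\int_{c/n}^\infty\phi_c(\tau)\,d\tau
\le-\frac1c\int_0^{c/n}\phi_c(\tau)\,d\tau\le\frac kn.
\]
Integrating \eqref{6.2} over $1/n\le\theta\le k$ therefore gives
$\lambda\log(kn)\le kD+k^2$, and we may take $A=kD+k^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1.3}]
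Suppose first that $X$ is large, and put $N=\lceil\log_pX\rceil$ and
$\lambda=2A/\log N$. Choose $n\in\{0,1,\dots,N\}$ to maximise
$p^{-n(s+\lambda)}J(p^n)$. If $n\ge1$, then \eqref{6.1} holds, and Lemma
\ref{lemma6.1} gives $n\le\sqrt N$. This bound is trivial when $n=0$. By
maximality and the trivial estimate $J(p^n)\le p^{2ns}$, we have
\[
J(X)\le J(p^N)\le p^{(N-n)(s+\lambda)}J(p^n)\le p^{N(s+\lambda)+s\sqrt N}.
\]
Since $p^N\le pX$, it follows that
\[
J(X)\le X^{s+C/\log\log X}
\]
for a suitable $C=C(k)$. After enlarging $C$, this holds for all $X\ge3$.

This is the theorem at the critical exponent $s=\frac12k(k+1)$. For any natural
number $m$, orthogonality identifies $J_{m,k}(X)$ with the $2m$th moment of
$\sum_{1\le x\le X}\er(\alpha_1x+\dots+\alpha_kx^k)$. When $m\le s$, H\"older's
inequality therefore gives $J_{m,k}(X)\le J(X)^{m/s}$. When $m\ge s$, the trivial
bound for this sum gives $J_{m,k}(X)\le X^{2m-2s}J(X)$. In both cases
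\[
J_{m,k}(X)\le X^{C/\log\log X}\bigl(X^m+X^{2m-\frac12k(k+1)}\bigr).
\]
This proves Theorem \ref{theorem1.3}, and with it Theorems \ref{theorem1.1} and
\ref{theorem1.2}.
\end{proof}

\end{document}
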